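\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Bi-Lipschitz embeddable sub-Riemannian manifolds]{A characterization of bi-Lipschitz embeddable sub-Riemannian manifolds in terms of commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth sub-Riemannian manifolds embed bi-Lipschitzly, on compact sets, into Euclidean space. There is no restriction on the dimension, the step or the singular set. The criterion is a logarithmic inequality between the values of finitely many commutators, and it also characterizes embeddability into Hilbert space. The logarithm reflects an obstruction which blow-ups cannot detect: we give two structures on $\R^4$ with the same blow-up limits, only one of which embeds. The embedding is built by a passage from local to global, combined with a construction of Assouad type on cells stretched in the horizontal directions.
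\end{abstract}

\maketitle

\section{Introduction}

A map $f$ between metric spaces is a bi-Lipschitz embedding if
\[
L^{-1}d(x,y)\le d(f(x),f(y))\le L\,d(x,y)
\]
for some $L$ and all $x,y$. A space which embeds in this way into some $\R^N$ must be doubling. Assouad \cite{As} proved the converse for snowflaked metrics, but it fails in general, and sub-Riemannian manifolds are the classical source of counterexamples. Their compact subsets are doubling. However, as Semmes \cite{Sem} deduced from Pansu's differentiation theorem \cite{Pa}, the Heisenberg group does not embed into Euclidean space. It does not embed into Hilbert space either \cite{CK,LeN}.

Differentiation almost everywhere says nothing about structures which are Riemannian off a null set. Seo \cite{Seo} showed that the Grushin plane, which is of this kind, does embed. The proof glues an embedding of the singular set to embeddings of Whitney cubes. Seo asked for conditions on a higher dimensional distribution under which an embedding exists, and conjectured that it exists for all Grushin spaces with monomial coefficients. Later work lowered the target dimension for Grushin planes \cite{Wu1,RV} and treated further Grushin spaces \cite{Wu2,Ro} and submanifolds of the Heisenberg group \cite{CLVZ}. These results concern particular families. In this paper we give a necessary and sufficient condition for an arbitrary smooth structure.

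Let $X_1,\dots,X_m$ be smooth vector fields on a connected $n$-manifold $M$. For a word $I=(i_1,\dots,i_l)$ put $|I|=l$ and $X_I=[X_{i_1},[X_{i_2},\dots,X_{i_l}]\dots]$. We assume that the $X_I$ with $|I|\le s$ span every tangent space. On a relatively compact open set this is just H\"ormander's condition. The Carnot--Carath\'eodory distance $d$ is the infimum of $\int|\alpha|$ over curves with velocity $\sum\alpha_iX_i$.

\begin{defn}\label{d:main}
Let $x\in M$ and $0<r\le1$. Given words $I_1,\dots,I_n$ of lengths $w_j\le s$, put $Y_j=r^{w_j}X_{I_j}$. This frame is \emph{maximal} at $(x,r)$ if $|\det(Y_1,\dots,Y_n)(x)|$ is as large as possible, and \emph{admissible} if it is at least half of the maximum. For an admissible frame write, near $x$,
\[
r^{|I|}X_I=\sum_j c_I^jY_j,\qquad \deg c_I^j=w_j-|I|.
\]
Let $V_w$ be the space of constant linear combinations of the $Y_j$ with $w_j=w$, these fields being orthonormal. For unit vectors $v\in V_1$ and $v'\in V_w$, the \emph{twist} $\tau(v,v')$ is the length of the $V_{w+1}$-component of $[v,v'](x)$. We let $\eta_0(v,v')$ be the largest of the numbers
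\[
|c_I^j(x)|\ \ (\deg c_I^j>0),\qquad |vc_I^j(x)|\ \ (\deg c_I^j=1),\qquad |v'c_I^j(x)|\ \ (\deg c_I^j=w).
\]
An empty maximum is $0$. Finally, put $\nu(1)=1$ and $\nu(w)=2$ for $w\ge2$.
\end{defn}

When $\eta_0$ is small, the frame keeps describing the balls about $x$ for roughly $\log(1/\eta_0)$ dyadic scales below $r$, and it does so also after we move along $v$ or $v'$. By \eqref{e:poly} below, $\tau$ and $\eta_0$ depend only on the values at $x$ of the commutators of length at most $2s$.

\begin{thm}\label{t:main}
The following conditions are equivalent.
\begin{enumerate}
\item Every compact subset of $(M,d)$ embeds bi-Lipschitzly into some Euclidean space.
\item Every compact subset of $(M,d)$ embeds bi-Lipschitzly into Hilbert space.
\item For every compact $K\subset M$ there are $C,r_0>0$ such that
\begin{equation}\label{e:crit}
\tau(v,v')^{\nu(w)}\le \frac{C}{\log\bigl(2+1/\eta_0(v,v')\bigr)}
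\end{equation}
for all $x\in K$, $0<r\le r_0$, all admissible frames, all $w$, and all unit $v\in V_1$, $v'\in V_w$. The right side is $0$ when $\eta_0=0$.
\end{enumerate}
\end{thm}

In the Heisenberg group $\eta_0=0$ and $\tau=1$ for the two generators. In the Grushin plane $\tau$ always vanishes. The implication $(2)\Rightarrow(1)$ answers the question of Lang and Plaut \cite{LP} affirmatively for sub-Riemannian manifolds. For general doubling spaces a negative answer is given in the recent preprint \cite{OA}.

Our first application shows that the logarithmic threshold really occurs. By a \emph{blow-up limit} we mean a pointed Gromov--Hausdorff limit of $(M,d/r_i,p_i)$, where $r_i\to0$ and the points $p_i$ stay in a compact set.

\begin{thm}\label{t:ex}
For $\gamma>0$ let $M_\gamma$ be $\R^4$ with the vector fields
\[
\partial_x,\qquad \partial_y+\tfrac12x^2\partial_z,\qquad \partial_u,\qquad u\,\partial_z,\qquad e^{-|x|^{-\gamma}}\partial_z .
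\]
All compact subsets of $M_\gamma$ embed bi-Lipschitzly into Euclidean space, or into Hilbert space, if and only if $\gamma\le1$. The collection of blow-up limits of $M_\gamma$ does not depend on $\gamma$.
\end{thm}

The second application contains the conjecture in \cite[Section 5]{Seo}.

\begin{cor}\label{c:gr}
Suppose that $M=\R^n$ and that each $X_i$ has the form $f(x_1,\dots,x_{j-1})\partial_j$, with $f$ smooth. Then every compact subset embeds bi-Lipschitzly into Euclidean space. The space $\R^k\times\R^l$ with the fields $\partial_{x_i}$ and $x^{\alpha^j}\partial_{y_j}$, for arbitrary multi-indices $\alpha^j$, embeds globally.
\end{cor}

The paper is organized as follows. Section 2 recalls the scaling theorem of Nagel, Stein and Wainger, proves a form of Seo's gluing theorem, and introduces the weighted frames on which we argue by induction. Section 3 proves Theorem \ref{t:main}. Section 4 contains the applications, and Section 5 some questions.

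\section{Preliminaries}

\subsection{Notation and Terminology}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on the fixed data, and $a\approx b$ if also $b\lesssim a$. The point $\exp(Y)x$ is obtained from $x$ by flowing along $Y$ for unit time.

\begin{defn}
Let $(E,\delta)$ be a metric space and $H:E\to[0,\infty)$. We say that $E$ \emph{embeds above $H$}, with constants $L$ and $N$, if some $f:E\to\R^N$ satisfies
\begin{equation}\label{e:above}
\begin{aligned}
|f(x)-f(y)|&\le L\bigl(\delta(x,y)+H(x)+H(y)\bigr),\\
\delta(x,y)&\le L\bigl(|f(x)-f(y)|+H(x)+H(y)\bigr).
\end{aligned}
\end{equation}
\end{defn}

For $H=0$ this is bi-Lipschitz embeddability. The property persists when $H$ is replaced by $H'\gtrsim H$, and it is trivial when $H\gtrsim\diam E$. We may always take $f$ Lipschitz. Indeed, McShane's formula $\inf_y\{f_i(y)+L\delta(x,y)+LH(y)\}$ gives an $L$-Lipschitz function which differs from $f_i(x)$ by at most $LH(x)$.

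\subsection{Basic Theorems}
The next theorem goes back to \cite{NSW}. For the uniform version, with an arbitrary nearly maximal frame, see \cite{St,SS}.

\begin{thm}[Nagel--Stein--Wainger]\label{t:nsw}
Let $K\subset M$ be compact. Then $(K,d)$ is doubling. Near $K$, the distance $d$ is locally comparable to the infimum of the $t$ for which the two points are joined in unit time by a curve with velocity $\sum_{|I|\le s}\alpha_IX_I$, $|\alpha_I|\le t^{|I|}$.

Moreover, there are $r_0,\rho>0$ such that for $x\in K$, $r\le r_0$ and every admissible frame, $\Phi(u)=\exp(\sum u_jY_j)x$ is a diffeomorphism of $B(0,\rho)\subset\R^n$ onto an open set. The fields $\Phi^*(rX_i)$ are bounded in every $C^k$, and the matrix $(\Phi^*Y_j)$ has bounded inverse, uniformly in $x$, $r$ and the frame.
\end{thm}

We also need a vertical versus horizontal inequality, of the kind proved for the Heisenberg group in \cite{ANT,LaN}.

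\begin{lemma}\label{l:vert}
Let $G$ be a Carnot group and $Z$ an element of the second layer of its Lie algebra. For every smooth compactly supported function $F$ with values in Hilbert space,
\[
\sum_{k\in\mathbb Z}4^k\|F(\cdot\,e^{4^{-k}Z})-F\|_{L^2(G)}^2\lesssim\|\nabla_HF\|_{L^2(G)}^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $F$ is scalar. Let $F_l$ be its spectral projection to $[4^l,4^{l+1})$ for the sub-Laplacian $\mathcal L$. Folland's estimate $\|ZF_l\|_2\lesssim\|\mathcal LF_l\|_2$ \cite{Fo} gives
\[
2^k\|F(\cdot\,e^{4^{-k}Z})-F\|_2\lesssim\sum_l2^k\min(1,4^{l-k})\|F_l\|_2=\sum_l2^{-|k-l|}\,2^l\|F_l\|_2 .
\]
Now use Young's inequality and $\sum4^l\|F_l\|_2^2\le\|\nabla_HF\|_2^2$.
\end{proof}

\subsection{Gluing Embeddings}
The following lemma is a relative version of the main theorem of \cite{Seo}; see also \cite{Ro,EB}.

\begin{lemma}\label{l:glue}
Let $(E,\delta)$ be a metric space, and let $0\le h\lesssim H$ be functions on $E$. Assume:
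\begin{enumerate}
\item[(G1)] $h(y)\lesssim h(x)+\delta(x,y)$ for all $x,y$;
\item[(G2)] if $h(x)\le At$, then a $t/A$-separated subset of $B(x,At)$ has at most $N(A)$ points.
\end{enumerate}
Suppose that $E$ embeds above $H$. Suppose also that, for some $\kappa\in(0,1]$, the ball $B(x,\kappa t)$ embeds above $h$, with uniform constants, whenever $H\ge t>0$ on $B(x,t)$. Then $E$ embeds above $h$, with constants depending only on those in the hypotheses.
\end{lemma}

\begin{proof}
Put $t(x)=\frac12\inf_y\{H(y)+\delta(x,y)\}$. This function is $\frac12$-Lipschitz, $h\lesssim t$ by (G1), and $H\ge t(x)$ on $B(x,t(x))$. A Lipschitz embedding $f$ above $H$ is also an embedding above $t$.

Choose a maximal family of points $x_Q$ with $t_Q=t(x_Q)>0$ and $\delta(x_Q,x_{Q'})\ge\frac\kappa4\min(t_Q,t_{Q'})$. Let $B_Q=B(x_Q,\kappa t_Q)$. The concentric balls of half the radius cover $\{t>0\}$. Let $f_Q$ be a Lipschitz embedding of $B_Q$ above $h$ with $f_Q(x_Q)=0$. Let $\varphi_Q:E\to[0,1]$ be $2/(\kappa t_Q)$-Lipschitz, equal to $1$ on the half ball and to $0$ off $B_Q$.

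For a large constant $A$, call $Q,Q'$ adjacent if $A^{-1}\le t_Q/t_{Q'}\le A$ and $\delta(x_Q,x_{Q'})\le A\max(t_Q,t_{Q'})$. By (G2), boundedly many colors suffice to give adjacent indices different colors. Balls of one color are disjoint, so for each color the sum $g=\sum\varphi_Q\cdot(f_Q,t_Q)$ over that color is Lipschitz. We claim that $f$, $t$ and these sums together give the embedding.

Let $t(x)\ge t(y)$. If $\delta(x,y)\ge A_0t(x)$ with $A_0$ large, then $\delta(x,y)\lesssim|f(x)-f(y)|$. Assume $\delta(x,y)<A_0t(x)$. If $t(y)\le t(x)/2$, then $\delta(x,y)\lesssim t(x)-t(y)$. Otherwise choose $Q$ with $\varphi_Q(x)=1$. If $A$ is large in terms of $A_0$, then $y$ lies in no other ball of the color of $Q$. If $y\notin B_Q$, we get $|g(x)-g(y)|\ge t_Q\gtrsim\delta(x,y)$. If $y\in B_Q$, then $|f_Q(y)|\lesssim t_Q$, and so
\[
|f_Q(x)-f_Q(y)|\lesssim|f_Q(x)-\varphi_Q(y)f_Q(y)|+(1-\varphi_Q(y))t_Q\lesssim|g(x)-g(y)|.\qedhere
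\]
\end{proof}

\subsection{Weighted Frames}
Our induction passes to submanifolds, which need not be sub-Riemannian. We therefore work in a larger class.

\begin{defn}
A \emph{system} consists of a ball $U=B(0,\rho)\subset\R^n$, a smooth frame $Y_1,\dots,Y_n$ on $U$, weights $w_i\in\{1,\dots,s\}$, and a finite list of smooth functions $c$, called \emph{defects}, each with a degree in $\{1,\dots,s\}$. Write $[Y_i,Y_j]=\sum\gamma_{ij}^kY_k$ and $\deg\gamma_{ij}^k=w_k-w_i-w_j$. We require:
\begin{enumerate}
\item[(a)] each $\gamma_{ij}^k$ of positive degree is a defect of that degree;
\item[(b)] if $c$ is a defect and $\deg c>w_i$, then $Y_ic$ is a defect of degree $\deg c-w_i$.
\end{enumerate}
The \emph{core} is $B(0,\rho/2)$. A family of systems is \emph{bounded} if $\rho$, $1/\rho$, the number of defects, the inverse of the matrix $(Y_i)$, and for each $k$ the $C^k$ norms of the $Y_i$ and of the defects, are bounded.
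\end{defn}

From now on systems range over a bounded family, and constants depend only on the family. Define $V_w$ and $\tau_x(v,v')$ as in Definition \ref{d:main}, and put
\[
h(x)=\max_c|c(x)|^{1/\deg c},\qquad S_x(v)=\max_{\deg c=w}|vc(x)|\ \ (v\in V_w),\qquad \sigma(x)=\max_iS_x(Y_i).
\]
We call $h$ the \emph{height}. The family satisfies \emph{condition} (T) if for all $x\in U$ and all unit $v\in V_1$, $v'\in V_w$,
\begin{equation}\tag{T}
\tau_x(v,v')^{\nu(w)}\lesssim\frac1{\log(2+1/\eta)},\qquad\eta=h(x)+S_x(v)+S_x(v').
\end{equation}

An \emph{$r$-curve} is a curve $[0,1]\to U$ with velocity $\sum\alpha_iY_i$, where $|\alpha_i|\le r^{w_i}$. Let $\delta(x,y)$ be the infimum of the $r$ for which an $r$-curve joins $x$ to $y$. This is a metric, and
\begin{equation}\label{e:euc}
|x-y|\lesssim\delta(x,y)\lesssim|x-y|^{1/s}.
\end{equation}
In particular $\sigma$ and the $\gamma_{ij}^k$ are Lipschitz for $\delta$. For $u\in\R^n$ put $\|u\|=\max|u_i|^{1/w_i}$.

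For $J=(j_1,\dots,j_l)$ put $Y_J=Y_{j_1}\cdots Y_{j_l}$ and $w(J)=w_{j_1}+\dots+w_{j_l}$. A function $\varphi$ has \emph{order} $e\in\mathbb Z$ if $|Y_J\varphi|\le C_J\,h^{\max(e-w(J),0)}$ for every $J$. Defects and the $\gamma_{ij}^k$ have order equal to their degree. A function bounded in every $C^k$ has every order $e\le0$. Orders add under multiplication, and $Y_i$ lowers the order by $w_i$.

The next lemma is the usual computation in canonical coordinates \cite{NSW,SS}.

\begin{lemma}\label{l:chart}
Let $x$ be in the core, and let $Z_i=\lambda_iY_i$ with $0<\lambda_i\le\lambda_0$, where $\lambda_0$ is a small constant. Put $\Psi(u)=\exp(\sum u_iZ_i)x$. Suppose that the functions $\lambda_i\lambda_j\lambda_k^{-1}\gamma_{ij}^k$ and their $Z$-derivatives of each order are bounded on $\Psi(B(0,1))$. Then $\Psi$ is a diffeomorphism on a ball $B(0,\rho_1)$ of uniform radius. On this ball the fields $\Psi^*Z_i=\partial_i+O(|u|)$ are bounded in every $C^k$, and so is $\varphi\circ\Psi$ whenever $\varphi$ and its $Z$-derivatives are bounded.
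\end{lemma}

\begin{proof}
The map $u\mapsto\exp(\sum u_iY_i)x$ is a diffeomorphism on a ball of uniform radius, so $\Psi$ is one as well. Write $\partial_j\Psi=\sum\Theta_j^kZ_k$. The matrix $P(t)=t\Theta(tu)$ solves
\[
P'=\mathrm{Id}-\Gamma P,\qquad P(0)=0,\qquad \Gamma^k_l=\sum_iu_i\,\lambda_i\lambda_l\lambda_k^{-1}\gamma_{il}^k(\Psi(tu)).
\]
Hence $\Theta=\mathrm{Id}+O(|u|)$, and $C^k$ bounds for the composed structure functions give a $C^k$ bound for $\Theta$. In turn, a $C^k$ bound for $\Theta$ gives a $C^{k+1}$ bound for $\varphi\circ\Psi$ for all $\varphi$ as in the statement. We conclude by induction on $k$.
\end{proof}

\begin{lemma}\label{l:resc}
The height satisfies {\rm(G1)} on $U$ and {\rm(G2)} on the core. There are constants $r_0,\kappa_0>0$ with the following property. Let $x$ be in the core, $0<r\le r_0$ and $h(x)\le r$, and take $\lambda_i=r^{w_i}$. Then the fields $\Psi^*Z_i$ and the functions $r^{-\deg c}c\circ\Psi$ form a system $\mathcal S_{x,r}$ on $B(0,\rho_1)$, and these systems form a bounded family. The image of the core of $\mathcal S_{x,r}$ contains the $\delta$-ball $B(x,\kappa_0r)$. On that core the new distance is comparable to $\delta/r$, the new height is $h/r$, and $S,\sigma,\tau$ are unchanged. In particular, {\rm(T)} is inherited.
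\end{lemma}

\begin{proof}
Along an $r$-curve with $r\lesssim1$, the function $m=\max_cr^{-\deg c}|c|$ satisfies $m'\lesssim m+1$ by (b). Gronwall's inequality gives (G1). Thus $h\lesssim r$ on $\Psi(B(0,1))$, and there $r^{-e}\varphi$ has bounded $Z$-derivatives for each $\varphi$ of order $e$. So Lemma \ref{l:chart} applies.

A $\kappa r$-curve with $\kappa\le1$ has speed $O(\kappa)$ in the chart. For small $\kappa$ it cannot leave the chart if it starts in the core, nor leave the core if it starts at the center. This gives the assertions about balls and distances. The others follow from the definitions. For (G2), apply \eqref{e:euc} in $\mathcal S_{x,r}$ with $r=At/\kappa_0$, or in the original system if this number exceeds $r_0$.
\end{proof}

\subsection{The Systems of a Sub-Riemannian Manifold}\label{s:sr}
Take $x\in K$, $r\le r_0$ and an admissible frame, and identify $B(0,\rho)$ with its image under the chart $\Phi$ of Theorem \ref{t:nsw}. As defects take the $c_I^j$ and $\gamma_{ij}^k$ of positive degree, together with the derivatives required by (b). These systems form a bounded family. Let $h_0=\max|c_I^j|^{1/\deg c_I^j}$, the maximum being over positive degrees.

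\begin{lemma}\label{l:sr}
We have $h\approx h_0$ and $\log(2+1/\eta)\approx\log(2+1/\eta_0)$. On the core,
\begin{equation}\label{e:comp}
d(y,y')\lesssim r\,\delta(y,y')\lesssim d(y,y')+r\,h(y).
\end{equation}
\end{lemma}

\begin{proof}
By the Jacobi identity, $[Y_i,r^{|I|}X_I]$ is a fixed linear combination of the fields $r^{|I'|}X_{I'}$ with $|I'|=w_i+|I|$. So $\gamma_{il}^j$ is a linear combination of coefficients $c_{I'}^j$ of the same degree, and
\begin{equation}\label{e:poly}
Y_ic_I^j=\bigl(\text{a linear combination of the }c_{I'}^j\text{ with }|I'|=w_i+|I|\bigr)-\sum_lc_I^l\gamma_{il}^j .
\end{equation}
Hence $Y_i$ takes a homogeneous polynomial of degree $e$ in the $c_I^j$ to one of degree $e-w_i$. Every defect is such a polynomial. A homogeneous polynomial of degree $e>0$ is $O(h_0^e)$, so $h\approx h_0$.

Now apply $v\in V_w$ to a monomial of degree $w$. When $v$ falls on a factor of degree other than $w$, the resulting term contains a factor of positive degree and is $O(h_0)$. It follows that $\eta_0\lesssim\eta\lesssim\eta_0^{1/s}$.

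The first inequality in \eqref{e:comp} is part of Theorem \ref{t:nsw}. For the second we may assume that $y$ and $y'$ are joined by a horizontal curve of length $tr$, with $t+h(y)$ small. The curve then stays in the chart. Put $t'=A(t+h(y))$. As long as $h\le t'$ along the curve, the coefficient of $Y_j$ in its velocity is $O(t\,t'^{\,w_j-1})$. So this part of the curve is a $CA^{-1/s}t'$-curve, and (G1) gives $h\le t'/2$ on it if $A$ is large. By continuity this holds along the whole curve, and $\delta(y,y')\lesssim t'$.
\end{proof}

\section{Bi-Lipschitz embeddable sub-Riemannian manifolds}

The main step toward $(3)\Rightarrow(1)$ in Theorem \ref{t:main} is the following.

\begin{prop}\label{p:main}
For a bounded family of systems satisfying {\rm(T)}, the cores embed above $h$ with uniform constants.
\end{prop}

\noindent{\bf Outline of Proof}\\
Condition (T) restricts the twist only in directions along which the defects vary slowly. At scales above $h+\sigma$ all directions are of this kind, and we construct an embedding directly in Subsection \ref{s:cells}. Where $\sigma$ is bounded below, some defect has a regular zero set, and each point lies within distance $O(h)$ of it. There we use induction on the dimension (Subsection \ref{s:hyp}). In Subsection \ref{s:ind} we split the scales into three ranges, each of which is covered by one of these two arguments.

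At height $h$ the frame stops being admissible and is replaced by one of smaller total weight. A second induction, in Subsection \ref{s:glob}, then gives $(3)\Rightarrow(1)$. We prove $(2)\Rightarrow(3)$ in Subsection \ref{s:nec}. The implication $(1)\Rightarrow(2)$ is trivial.

\subsection{Embedding Above $h+\sigma$}\label{s:cells}
For $x\in U$ and $0<r\le1$ put
\[
\eps(x,r)=r+\sigma(x)+\max_cr^{-\deg c}|c(x)| .
\]

\begin{lemma}\label{l:eps}
\begin{enumerate}
\item If $\delta(x,y)\le\Lambda r\lesssim1$ and $\Lambda\ge1$, then $\eps(y,r)\lesssim\Lambda^{s+1}\eps(x,r)$.
\item Let $\varphi$ be a defect or one of the $\gamma_{ij}^k$, and let $e=\deg\varphi-w(J)$. Unless $J$ is empty and $\deg\varphi=0$, we have $r^{-e}|Y_J\varphi|\le C_J\,\eps(\cdot,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a $2\Lambda r$-curve from $x$ we have $\sigma\lesssim\Lambda\eps(x,r)$. We show by induction on $e=\deg c$ that $|c|\lesssim r^e\Lambda^{e+1}\eps(x,r)$ on this curve. The derivative of $c$ is bounded by a sum of terms $(2\Lambda r)^{w_i}|Y_ic|$. For $w_i<e$ use the induction hypothesis, for $w_i=e$ the bound on $\sigma$, and for $w_i>e$ the inequality $r\le\eps(x,r)$.

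(2) If $e>0$, then $Y_J\varphi$ is a defect of degree $e$. If $e=0$, then $|Y_J\varphi|\le\sigma$. If $e<0$, then $r^{-e}\le r$.
\end{proof}

\begin{lemma}\label{l:model}
Under {\rm(T)}, the core embeds above $h+\sigma$. More generally, a subset of the core of $\delta$-diameter at most $t$ embeds above $h+t\sigma$.
\end{lemma}

We follow Assouad's scheme of colored bump functions. To sum the scales in finitely many dimensions, we take each new direction orthogonal to the horizontal derivatives of the map built so far. Orthogonality between scales is used for the same purpose by Tao \cite{Tao}; compare also \cite{NN,DS}. The new point is that the supports are stretched horizontally, by an amount determined by the twist.

\begin{proof}
\emph{Step 1: the cells.} Let $\theta(x)$ be the largest of the numbers $|\gamma_{ij}^k(x)|^{\nu(w_j)/2}$ with $w_i=1$ and $w_k=w_j+1$. By (T),
\begin{equation}\label{e:theta}
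\theta(x)^2\lesssim1/\log\bigl(2+1/(h(x)+\sigma(x))\bigr).
\end{equation}
Put
\[
\ell(x,r)=\log\bigl(2+1/\eps(x,r)\bigr),\qquad a(x,r)=\theta(x)+1/\ell(x,r).
\]
Then $a\lesssim1$. For $r<r'$ we have $\eps(x,r)\ge(r/r')\eps(x,r')$, and so
\begin{equation}\label{e:scales}
a(x,r')\lesssim\bigl(1+\log(r'/r)\bigr)\,a(x,r).
\end{equation}

Let $r$ be a power of $2$, smaller than a small constant $r_1$. Let $P_r$ be the set of points of the core where $h+\sigma\le r$. For $x\in P_r$ put
\[
\lambda_i=r/a(x,r)\ \text{ if }w_i=1,\qquad\lambda_i=r^{w_i}\ \text{ if }w_i\ge2 .
\]
Let $\Psi_x$ be the corresponding map of Lemma \ref{l:chart}, and call $Q(x,\beta)=\Psi_x(B(0,\beta))$ a \emph{cell} of scale $r$.

Write $\ell=\ell(x,r)$ and $\eps=\eps(x,r)$, so that $r\le\eps\le3$. If $y\in Q(x,1)$, then $\delta(x,y)\lesssim\ell r\lesssim r^{1/2}$. By Lemma \ref{l:eps}(1), $\eps(y,r)$ and $\eps$ agree up to a factor $C\ell^{s+1}$. Also $|\theta(y)-\theta(x)|\lesssim(\ell r)^{1/2}\lesssim1/\ell$. Therefore
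\begin{equation}\label{e:slow}
a(y,r)\approx a(x,r),\qquad h(y)\lesssim r,\qquad\sigma(y)\lesssim r^{1/2}\qquad(y\in Q(x,1)).
\end{equation}

We check the hypothesis of Lemma \ref{l:chart}. Apart from the undifferentiated structure functions of degree $0$, Lemma \ref{l:eps} bounds a $Z$-derivative of order $l$ of a structure function by $C_l\,\ell^{l+s+3}\eps$, which is bounded. A structure function of degree $0$ equals $a(x,r)^{-q}\gamma_{ij}^k$, where $q$ is the number of ones among $w_i,w_j$. It is bounded because $\theta(y)\lesssim a(x,r)$. Thus Lemma \ref{l:chart} applies on $B(0,\rho_1)$.

By \eqref{e:slow}, intersecting cells of the same scale have comparable numbers $\lambda_i$. Hence there is a constant $K_0$ with the following property. If $\beta\le\rho_1/K_0$ and $Q(x,\beta)$ meets $Q(x',\beta)$, then
\begin{equation}\label{e:engulf}
Q(x',\beta)\subset Q(x,K_0\beta),
\end{equation}
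and $\Psi_x^{-1}Q(x',\beta')$ contains a ball of radius $\beta'/K_0$ for each $\beta'\le\beta$.

Finally, fix $y\in U$ and consider the scales $r$ at which $y$ lies in some cell. By \eqref{e:slow} their number is $O(\log(2+1/(h(y)+\sigma(y))))$, and at these scales $h(y)\lesssim r$ and $\eps(y,r)\lesssim h(y)/r+r^{1/2}$. The first fact and \eqref{e:theta} bound the sum of $\theta(y)^2$. The second bounds the sum of $\ell(y,r)^{-2}$ by a multiple of $\sum j^{-2}$. Over these scales, therefore,
\begin{equation}\label{e:sum}
\sum_ra(y,r)^2\lesssim1 .
\end{equation}

\emph{Step 2: the maps.} Put $\beta_1=\rho_1/K_0^2$, and let $b\ll\beta_1$ be a constant fixed in Step 4. At each scale $r$ choose a maximal family of points $x_Q\in P_r$ with disjoint cells $Q(x_Q,b)$. The cells $Q(x_Q,K_0b)$ cover $P_r$. By a volume count in the charts, we can color the family with boundedly many colors so that the cells $Q(x_Q,K_0\beta_1)$ of one color are disjoint.

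Let $\psi_Q=r\,\chi\circ\Psi_{x_Q}^{-1}$, where $0\le\chi\le1$ is a fixed smooth function equal to $1$ on $B(0,K_0b)$ and supported in $B(0,2K_0b)$. Write $a_Q$ and $\lambda_i^Q$ for the parameters of the cell. Then
\begin{equation}\label{e:bump}
|Y_i\psi_Q|\lesssim r/\lambda_i^Q,\qquad|Y_lY_i\psi_Q|\lesssim r/(\lambda_l^Q\lambda_i^Q).
\end{equation}

Let $p$ be a large integer, also fixed in Step 4. Choose one color and one residue class modulo $p$, and use only the cells of this color with scales $2^{-k}$, $k$ in this class. Define
\[
f=\sum_Q\psi_Q\,e_Q:U\to\R^{n+1},
\]
where the unit vectors $e_Q$ are chosen from large scales to small. Namely, let $f_{>r}$ be the part of the sum with scales larger than $r$. For $Q$ of scale $r$, take $e_Q$ orthogonal to all the vectors $Y_if_{>r}(x_Q)$ with $w_i=1$.

\emph{Step 3: the Lipschitz bound.} Let $w_i=1$, let $Q$ have scale $r$, and let $y$ be in the support of $\psi_Q$. Join $x_Q$ to $y$ by the radial path of the chart. Suppose that a point of the path lies in the support of $\psi_{Q'}$, of scale $2^jr$ with $j\ge1$. Then $a_{Q'}\lesssim j\,a_Q$ by \eqref{e:scales} and \eqref{e:slow}, so $\lambda_l^Q/\lambda_l^{Q'}\lesssim j2^{-j}$ for all $l$. By \eqref{e:bump}, the derivative of $Y_i\psi_{Q'}$ along the path is $O(j^22^{-j}a_Q)$. Summing over $j$ gives
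\[
|Y_if_{>r}(y)-Y_if_{>r}(x_Q)|\lesssim a_Q .
\]
By the choice of $e_Q$, we get $|\langle Y_if_{>r}(y),e_Q\rangle|\lesssim a_Q$. Since also $|Y_i\psi_Q|\lesssim a_Q$, adding the terms of scale $r$ increases $|Y_if_{>r}(y)|^2$ by at most $Ca(y,r)^2$. Now \eqref{e:sum} and \eqref{e:bump} give, on $U$ and for every $r>0$,
\begin{equation}\label{e:der}
|Y_if_{>r}|\lesssim r^{1-w_i}\qquad(1\le i\le n),
\end{equation}
with constants independent of $p$. So $f_{>r}$ varies by $O(r)$ along an $r$-curve. As $|f-f_{>r}|\le2r$, the map $f$ is Lipschitz for $\delta$.

\emph{Step 4: the co-Lipschitz bound.} Let $F$ consist of the inclusion $U\subset\R^n$ and the maps $f$ for all colors and classes. Let $x\ne y$ be in the core. We may assume that $|x-y|$ is small. Then $y=\exp(\sum u_iY_i)x$ with $|u|\approx|x-y|$, and $\delta(x,y)\le\|u\|$. If $\|u\|$ is attained at an index of weight $1$, then $\delta(x,y)\lesssim|x-y|$ and we are done.

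Otherwise choose a dyadic $r$ with $\|u\|$ comparable to a small fixed multiple of $\beta_1r$. If $x\notin P_r$, then $\delta(x,y)\lesssim h(x)+\sigma(x)$, and again we are done. If $x\in P_r$, then $y=\Psi_x(u')$ with $u_i'=u_i/\lambda_i$, and $\beta_2\le|u'|<\beta_1$ for a constant $\beta_2>0$ independent of $b$ and $p$. Fix $b<\beta_2/(2K_0^2)$.

Choose $Q$ of scale $r$ with $\psi_Q(x)=r$, and let $f$ be the map that contains it. By \eqref{e:engulf}, $\psi_Q(y)=0$, and $y\in Q(x_Q,K_0\beta_1)$. So all bumps of this scale and color vanish at $y$, and the terms of scale $r$ contribute exactly $re_Q$ to $f(x)-f(y)$. The smaller scales contribute $O(2^{-p}r)$. The larger scales are at least $2^pr$. Integrating \eqref{e:der} along $\exp(t\sum u_iY_i)x$, we see that they contribute $O(|x-y|+2^{-p}r)$. For a large constant $p$ we obtain
\[
\delta(x,y)\lesssim r\lesssim|f(x)-f(y)|+|x-y| .
\]
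This proves the first assertion.

Now let $E$ have diameter at most $t$. If $h\ge Ct$ at some point of $E$, with $C$ large, then $h\ge t$ on $E$ by (G1) and there is nothing to prove. Otherwise apply the first assertion to $\mathcal S_{x,r}$, with $x\in E$ and $r$ a large multiple of $t$. If this $r$ exceeds $r_0$, use the original system.
\end{proof}

\subsection{Reduction to a Hypersurface}\label{s:hyp}

\begin{lemma}\label{l:hyp}
Assume Proposition \ref{p:main} in dimension $n-1$. Consider a bounded family of $n$-dimensional systems with {\rm(T)} and $\sigma(0)\gtrsim1$. There is $\kappa_1>0$ such that, if $h(0)\le\kappa_1$, the $\delta$-ball $B(0,\kappa_1)$ embeds above $h$ with uniform constants.
\end{lemma}

\begin{proof}
Choose a defect $c_*$ and an index $j$ with $\deg c_*=w_j$ and $|Y_jc_*|\gtrsim1$ on a ball of uniform radius about $0$. If $\kappa_1$ is small, then near $0$ the set $\{c_*=0\}$ is a graph $\Sigma$ over an $(n-1)$-ball of uniform radius, with uniform $C^k$ bounds. Flowing along $Y_j$ for time $O(|c_*(x)|)$ takes $x\in B(0,\kappa_1)$ to a point $\pi x$ in the core of $\Sigma$. By (G1),
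\begin{equation}\label{e:pi}
\delta(x,\pi x)+h(\pi x)\lesssim h(x).
\end{equation}

For $i\ne j$ put $b_i=Y_ic_*/Y_jc_*$ and $W_i=Y_i-b_iY_j$, and give $W_i$ the weight $w_i$. These fields form a frame on $\Sigma$. The function $b_i$ has order $w_j-w_i$, so $W_i$ lowers orders by $w_i$. The coefficient of $W_k$ in $[W_i,W_l]$ is
\begin{equation}\label{e:new}
\gamma_{il}^k-b_i\gamma_{jl}^k-b_l\gamma_{ij}^k,
\end{equation}
and it has order $w_k-w_i-w_l$. As defects on $\Sigma$ take the old defects, the functions \eqref{e:new} of positive degree, and the $W$-derivatives required by (b). We obtain a bounded family of systems, whose data we mark with a star. Each new defect has order equal to its degree, so $h^*\approx h$ on $\Sigma$.

We check (T) at $x\in\Sigma$. To a unit vector $v=\sum v_iW_i$ of weight $w$ associate $\hat v\in V_w$, where
\[
\hat v=\sum v_iY_i\ \text{ if }w\ne w_j,\qquad \hat v=\sum v_i\bigl(Y_i-b_i(x)Y_j\bigr)\ \text{ if }w=w_j .
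\]
Then $|\hat v|\approx1$. A product of two functions of orders $e$ and $-e$, with $e\ne0$, is $O(h)$. Applying this to $b_iY_jc$ and to the last two terms of \eqref{e:new}, we find
\[
S_x(\hat v)\le S_x^*(v)+Ch(x),\qquad\tau^*_x(v,v')\le\tau_x(\hat v,\hat v')+Ch(x).
\]
So (T) holds on $\Sigma$, and the core of $\Sigma$ embeds above $h$ for the metric $\delta^*$.

In view of \eqref{e:pi}, it remains to show that $\delta^*(x,y)+h(x)\approx\delta(x,y)+h(x)$ for $x,y\in\pi(B(0,\kappa_1))$. On an $r$-curve of $\Sigma$ from $x$, with $h(x)\le r\lesssim 1$, we have $h\lesssim r$, and hence $r^{w_i}|b_i|\lesssim r^{w_j}$. It is therefore a $Cr$-curve in $U$. This gives one inequality.

For the other, pass to $\mathcal S_{x,r}$ with $r=A(\delta(x,y)+h(x))$. The function $r^{-w_j}c_*$ is bounded in $C^2$ in this chart, and its gradient at the center is bounded below. Its zero set in a ball of uniform radius is thus a graph of bounded slope. For a large constant $A$ this ball contains $y$, so $x$ and $y$ are joined in the zero set by a path of bounded speed. Its velocity $\sum\alpha_iY_i$ satisfies $|\alpha_i|\lesssim r^{w_i}$. Being tangent to $\Sigma$, it equals $\sum_{i\ne j}\alpha_iW_i$. Hence $\delta^*(x,y)\lesssim r$.
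\end{proof}

\subsection{Embedding Above the Height}\label{s:ind}

\begin{proof}[Proof of Proposition \ref{p:main}]
We use induction on $n$, the case $n=0$ being trivial. By Lemma \ref{l:model}, the core embeds above $H=h+\sigma$. By Lemma \ref{l:glue}, it suffices to embed above $h$ the ball $E=B(x,\kappa t)$ of the core, where $h(x)+\sigma(x)\ge t$ and $\kappa$ is a small constant. If $h(x)\ge t/2$, then $h\gtrsim t$ on $E$, and this is trivial. So we may assume that
\[
\sigma_0:=\sigma(x)\ge t/2,\qquad\diam E\le4\kappa\sigma_0,\qquad\sigma\approx\sigma_0\ \text{ on }E .
\]

We claim that $E$ embeds above $h/\sigma_0$. This is trivial if $h\ge\kappa\sigma_0^2$ on $E$. Otherwise choose $x'\in E$ with $h(x')<\kappa\sigma_0^2$. Put $r=c_0\sigma_0$, with a constant $c_0$ that makes $r\le r_0$. For small $\kappa$ we have $h(x')\le r$ and $\eps(x',r)\lesssim\sigma_0$. By Lemma \ref{l:eps}, the defects of $\mathcal S_{x',r}$ and all their derivatives along the frame are $O(\sigma_0)$.

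We may therefore add to the list of defects of $\mathcal S_{x',r}$ all its defects divided by $\sigma_0$. The enlarged systems form a bounded family, with bounds independent of $\kappa$. They satisfy (T), since adding defects can only increase $\eta$. Their data $h^\sharp,\sigma^\sharp$ satisfy
\[
\sigma^\sharp(0)\gtrsim1,\qquad h^\sharp(0)\lesssim\kappa^{1/s},\qquad h^\sharp\lesssim h/(r\sigma_0),
\]
and $E$ lies within distance $O(\kappa)$ of the center. For small $\kappa$, Lemma \ref{l:hyp} proves the claim.

Now apply Lemma \ref{l:glue} to $E$ with $H=h/\sigma_0$. We must treat subsets of $E$ of diameter at most $2t'$ on which $h\ge t'\sigma_0$. By Lemma \ref{l:model}, such a set embeds above $h+2t'\sigma$, and this is $O(h)$.
\end{proof}

\subsection{Global Bi-Lipschitz Embedding}\label{s:glob}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{t:main}]
Let $K$ be compact, and use (3) on a compact neighborhood of $K$. Consider the systems of Subsection \ref{s:sr} given by maximal frames at $(x,r)$, with $x\in K$ and $r\le r_0$. Ratios of determinants are uniformly Lipschitz in the charts. So, after decreasing $\rho$, such a frame is admissible at $(y,r)$ for every $y$ in its chart. By Lemma \ref{l:sr}, these systems satisfy (T).

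We prove the following by induction on $q$. There is $\kappa_q>0$ such that $K\cap B(x,\kappa_qr)$ embeds bi-Lipschitzly, with uniform constants, whenever some maximal frame at $(x,r)$ has total weight $\sum w_j\le q$. For $q<n$ there is nothing to prove.

Let the total weight be $q$. For small $\kappa_q$, the set $E=K\cap B(x,\kappa_qr)$ lies in the core. By Proposition \ref{p:main} and Lemma \ref{l:sr}, $(E,d)$ embeds above $H=rh_0$. Let $y\in E$ and $0<t\le H(y)$. By Cramer's rule $h_0\le2$, so $t\le2r$. There are $I$ and $j$ with
\[
e=w_j-|I|>0,\qquad |c_I^j(y)|\ge(t/r)^e .
\]
Compare determinants at $(y,t/3)$. Replacing $I_j$ by $I$ multiplies the determinant of our frame by at least $3^e$ in absolute value. On the other hand, any frame of total weight at least $q$ has at most twice the determinant of ours, since this is so at $(y,r)$ and $t/3\le r$. Thus the maximal frames at $(y,t/3)$ have total weight less than $q$, and $K\cap B(y,\kappa_{q-1}t/3)$ embeds. Lemma \ref{l:glue}, with $h=0$, completes the induction.

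Taking $q=ns$, we see that all balls of $K$ of some fixed radius embed uniformly. Lemma \ref{l:glue}, with $H$ constant, now embeds $K$.
\end{proof}

\subsection{Necessity of the Commutator Condition}\label{s:nec}
Suppose that a compact neighborhood of $K$ embeds into Hilbert space. By \eqref{e:comp}, the systems of Subsection \ref{s:sr} satisfy the hypothesis of the next proposition for small $r$. Together with Lemma \ref{l:sr}, it therefore proves $(2)\Rightarrow(3)$.

\begin{prop}
Suppose that the cores of a bounded family admit continuous maps $f$ into Hilbert space which satisfy \eqref{e:above} with $H=h$ and a uniform $L$. Then the inequality {\rm(T)} holds at $x=0$.
\end{prop}

\begin{proof}
Fix $v\in V_1$ and $v'\in V_w$. We may assume that $\tau=\tau_0(v,v')>0$, so $w<s$, and that $\eta$ is small. Let $R>0$ be small with $\eta\le R^2$. It suffices to prove
\begin{equation}\label{e:goal}
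\tau^{\nu(w)}\log(1/R)\lesssim1 .
\end{equation}

\emph{Step 1: lifting to a group.} Let $\mathfrak g$ be the free Lie algebra on generators $A,B$ of degrees $1,w$, modulo the terms of degree greater than $s$. Let $G$ be its simply connected group. For $\xi=\sum\xi_q\in\mathfrak g$, split by degree, put $|\xi|_G=\max|\xi_q|^{1/q}$. Let $B_R=\{e^\xi:|\xi|_G\le R\}$.

Let $\hat\xi$ be the vector field obtained by substituting $v,v'$ for $A,B$, and put $p(e^\xi)=\exp(\hat\xi)0$. Let $T\xi\in\R^n$ be the vector whose $j$th entry is the coefficient of $Y_j$ in $\hat\xi_{w_j}(0)$. Thus $|T[A,B]|=\tau$. By the Campbell--Hausdorff formula (see the appendix of \cite{NSW}), for each fixed $C$,
\begin{equation}\label{e:bch}
|p(ge^\xi)-\exp(\hat\xi)p(g)|\lesssim R^{s+1}\qquad(g,\ e^\xi\in B_{CR}).
\end{equation}

Each $g\in B_{CR}$ is a product of boundedly many factors $e^{tA}$ and $e^{t'B}$ with $|t|\lesssim R$ and $|t'|\lesssim R^w$. This holds for $R=1$ because $A$ and $B$ generate, and in general by dilation. Along the corresponding broken flow line from $0$ we have $S(v)+S(v')\lesssim R$. Induction on the degree, as in Lemma \ref{l:eps}, gives $|c|\lesssim R^{\deg c+1}$ along it for all defects. By \eqref{e:bch}, the same bound holds within Euclidean distance $O(R^{s+1})$ of $p(B_{CR})$. So $h\lesssim R^{1+1/s}$ there.

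For a bracket of $v,v'$ of degree $q$, the coefficient of $Y_j$ has order $w_j-q$, by induction on the bracket. Put $R_2=R^{1+1/s^2}$. It follows that, along the flow line from $p(g)$ to $\exp(\hat\xi)p(g)$, the coefficient of $Y_j$ in $\hat\xi$ is
\[
(T\xi)_j+O(R^{w_j+1/s})=(T\xi)_j+O(R_2^{w_j}).
\]
The $\delta$-distance between its endpoints is thus $O(\|T\xi\|+R_2)$.

This distance is also $\gtrsim\|T\xi\|$ when $\|T\xi\|\ge A_2R_2$. To see this, pass to $\mathcal S_{p(g),r}$ with $r=A_1\|T\xi\|$, and let $u_j=r^{-w_j}(T\xi)_j$. Then $A_1^{-s}\le|u|\lesssim1/A_1$, and the flow line ends at $u+O(|u|^2+R_2/r)$. This has length at least $|u|/2$ if first $A_1$ and then $A_2$ are large constants.

Put $F=f\circ p-f(0)$. By \eqref{e:bch} and \eqref{e:euc}, we have shown that for $g,e^\xi\in B_{CR}$,
\begin{equation}\label{e:star}
\|T\xi\|\lesssim|F(ge^\xi)-F(g)|+R_2,\qquad|F(ge^\xi)-F(g)|\lesssim\|T\xi\|+R_2 .
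\end{equation}
Multiply $F$ by a dilate of a fixed cutoff, so that it is unchanged on $B_{2R}$ and supported in $B_{3R}$. Then $|F(ge^\xi)-F(g)|\lesssim|\xi|_G+R_2$ on all of $G$. Below, $c$ denotes a small constant and $|B_R|$ is Haar measure.

\emph{Step 2: the case $w=1$.} Here $G$ is a Carnot group. Convolving $F$ on the right with a bump at scale $R_2$ changes it by $O(R_2)$ and gives a smooth $F_1$ with $\|\nabla_HF_1\|_2^2\lesssim|B_R|$. Let $Z=[A,B]$. By \eqref{e:star},
\[
|F_1(ge^{t^2Z})-F_1(g)|\gtrsim\sqrt\tau\,t\qquad\bigl(g\in B_R,\ \ CR_2/\sqrt\tau\le t\le cR\bigr).
\]
Summing over dyadic $t$ in Lemma \ref{l:vert} gives $\tau\log(c\sqrt\tau R/R_2)\lesssim1$. Since $\tau\log(1/\tau)$ is bounded above, \eqref{e:goal} follows.

\emph{Step 3: the case $w\ge2$.} Put $b=\max_{l\ge1}|T(\ad_A^lB)|^{1/l}$, so that $\tau\le b\lesssim1$. For $g\in B_R$ and $r\ge R_2$ consider
\[
\Gamma(t)=F(ge^{r^wB}e^{tA})-F(ge^{tA}).
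\]
We have $e^{r^wB}e^{tA}=e^{tA}e^\xi$ with $\xi=\sum_l(-t)^lr^w\ad_A^lB/l!$. If $t=\Lambda r/b$ with $\Lambda\ge1$, then
\[
\Lambda^{1/s}r\lesssim\|T\xi\|\lesssim\Lambda^{1-1/s}r .
\]
Also $|\Gamma(0)|\lesssim r$. Let $D(t)=(\Gamma(t)-\Gamma(0))/t$. By \eqref{e:star} there are constant integers $0<k_1<k_2$ such that
\[
|D(2^{k_1}r/b)|\ge2^{-k_1}b,\qquad|D(2^{k_2}r/b)|\le2^{-k_1-1}b,
\]
provided $r/b\le cR$. Hence $|D(2t)-D(t)|\gtrsim b$ for some $t=2^kr/b$ with $k_1\le k<k_2$. In terms of
\[
\beta(g,t)=t^{-1}\bigl|F(g)-2F(ge^{tA})+F(ge^{2tA})\bigr|,
\]
this says that $\beta(g,t)+\beta(ge^{r^wB},t)\gtrsim b$. Take $r=2^{-i}b$ and integrate over $g\in B_R$. By the right invariance of Haar measure,
\begin{equation}\label{e:beta}
b^2|B_R|\lesssim\sum_{k_1\le k<k_2}\|\beta(\cdot,2^{k-i})\|_2^2\qquad(R_2/b\le2^{-i}\le cR).
\end{equation}

Let $\mathcal E(t)=t^{-2}\|F(\cdot\,e^{tA})-F\|_2^2$. The parallelogram law gives $\|\beta(\cdot,t)\|_2^2=4(\mathcal E(t)-\mathcal E(2t))$, and $\mathcal E(t)\lesssim|B_R|$ for $t\gtrsim R_2$. So the right sides of \eqref{e:beta} sum over $i$ to $O(|B_R|)$. We obtain $b^2\log(cbR/R_2)\lesssim1$, which implies \eqref{e:goal}.
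\end{proof}

This completes the proof of Theorem \ref{t:main}.

\section{Applications}

\subsection{Blow-up Limits and Nonembedding}

\begin{proof}[Proof of Theorem \ref{t:ex}]
Call the fields $X_1,\dots,X_5$, and put $b(x)=e^{-|x|^{-\gamma}}$, $b(0)=0$. We may take $s=2$. Up to sign, the nonzero brackets of length two are $x\partial_z$, $b'(x)\partial_z$ and $\partial_z$. An admissible frame consists of $rX_1,rX_2,rX_3$ and a multiple of $\partial_z$. If the last field has weight $1$, all twists vanish. On a compact set away from $\{x=0\}$ this is the case for all small $r$.

Near $\{x=0\}$, the only other possibility for the last field is $\pm r^2\partial_z$. The nonzero coefficients of positive degree are then $\pm u/r$ and $\pm b(x)/r$, and only $w=1$ gives a twist. We have $\tau\le|x|$ and $\eta_0\ge b(x)$, so \eqref{e:crit} holds if $\gamma\le1$.

Conversely, fix $r$ and let the point $(x,0,0,0)$ tend to the origin. The frame with $r^2\partial_z$ is eventually maximal. For $v=rX_1$ and $v'=rX_2$ we have $\tau=|x|$ and $\eta_0=\max(b(x)/r,|b'(x)|)$. Thus $\tau\log(1/\eta_0)\sim|x|^{1-\gamma}$, and \eqref{e:crit} fails if $\gamma>1$.

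Now let $r_i\to0$ and let $p_i=(x_i,y_i,z_i,u_i)$ converge. Put $m_i=r_i(r_i+|u_i|+b(x_i))$ and use the coordinates
\[
x=x_i+r_iX,\quad y=y_i+r_iY,\quad u=u_i+r_iW,\quad z=z_i+\tfrac12x_i^2r_iY+m_iZ .
\]
Either $x_i\to0$, and then $b'(x_i)\to0$, or $r_i^2/m_i\to0$. So along a subsequence the fields $r_iX_1,\dots,r_iX_5$ converge smoothly on compact sets to
\[
\partial_X,\quad\partial_Y,\quad\partial_W,\quad(\alpha+\lambda W)\partial_Z,\quad\beta\,\partial_Z,
\]
where $(\lambda,\alpha,\beta)=\lim(r_i,u_i,b(x_i))\,r_i/m_i$. The limit structure is complete and bracket generating, so the distances converge locally uniformly \cite{ALN}. Since $b$ takes all small nonnegative values, every triple with $\lambda,\beta\ge0$ and $\lambda+|\alpha|+\beta=1$ occurs, whatever the value of $\gamma$.
\end{proof}

\subsection{Spaces of Grushin Type}

\begin{proof}[Proof of Corollary \ref{c:gr}]
Let $f\partial_i$ and $g\partial_j$ be two fields of the stated form, with $i\le j$. Their bracket is $f(\partial_ig)\partial_j$, which has the same form. So an admissible frame consists of multiples of the coordinate fields, and $[Y_i,Y_j]$ is a multiple of $Y_i$ or of $Y_j$. For $v\in V_1$ and $v'\in V_w$, the bracket $[v,v']$ therefore has components only in $V_1$ and $V_w$. All twists vanish, and Theorem \ref{t:main} applies.

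In the monomial case, the maps $x_i\mapsto\lambda x_i$, $y_j\mapsto\lambda^{|\alpha^j|+1}y_j$ multiply distances by $\lambda$. Hence all balls about the origin embed with the same constants. The Arzel\`a--Ascoli theorem gives an embedding of the whole space.
\end{proof}

\section{Questions and Remarks}

Our target dimension is a product of numbers of colors, accumulated over two inductions. It is certainly far from optimal.

\begin{que}
If \eqref{e:crit} holds, can the target dimension be bounded in terms of $n$ and $s$ alone? What is its least value?
\end{que}

The exponents $\nu(w)$ come from the square sum \eqref{e:sum}, and so from the geometry of Hilbert space. This suggests that other targets have other thresholds.

\begin{que}
Is embeddability into $L^p$, $p>2$, characterized by \eqref{e:crit} with $\nu(w)$ replaced by $p\,\nu(w)/2$? In particular, do the compact subsets of $M_\gamma$ embed into $L^p$ exactly when $\gamma\le p/2$?
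\end{que}

Finally, the proof of necessity uses the flow lines of $v$ and $v'$, which may leave a given closed set. Theorem \ref{t:main} therefore does not decide which individual subsets of a nonembeddable manifold embed. For the Heisenberg group, partial results are in \cite{CLVZ}.

\end{document}
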